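\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle\lambda\rangle}

\title[Continuation through a spiral singularity]{Continuation of vortex sheets through a logarithmic spiral singularity}
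\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct vortex sheets that are analytic curves for $t<0$, turn into two-branched logarithmic spirals at $t=0$, and remain carried by rectifiable curves for all $t>0$. They solve the 2D Euler equations across the singular time, and the Birkhoff--Rott equation on both sides of it, with the velocity averaged wherever the sheet overlaps itself. The continuation comes from an existence theorem for self-similar sheets that needs neither smallness nor a large number of branches. The main tool is a bound on the Dirichlet energy of the trajectories of a planar vector field in terms of the total mass of its curl.
\end{abstract}

\maketitle

\section{Introduction}

We study $M\ge1$ vortex sheets $Z_j(t,\Gamma)\in\C$, parametrized by the circulation $\Gamma>0$ and moving according to the Birkhoff--Rott equation
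\begin{equation}\label{BR}
\p_tZ_j(t,\Gamma)^*=\frac1{2\pi i}\,\pv\sum_{l=1}^M\int_0^\infty\frac{\d\Gamma'}{Z_j(t,\Gamma)-Z_l(t,\Gamma')},
\end{equation}
where $z^*$ is the complex conjugate of $z$. At $t=0$ the sheets are pairwise disjoint logarithmic spirals
\begin{equation}\label{data}
Z_j^0(\Gamma)=c_j\Gamma^q,\qquad c_j\in\C\setminus\{0\},\quad q\in\C,\quad a\coloneqq\re q>1/2 .
\end{equation}
They are rays if $q$ is real. We put
\[
p\coloneqq\frac1a\in(0,2),\qquad \beta\coloneqq\frac1{2a-1},\qquad k\coloneqq\beta q=\mu+i\nu ,
\]
so that $2\mu=\beta+1$. The circulation in a disc of radius $R$ is proportional to $R^p$. To make the integral in \eqref{BR} converge at infinity we assume that
\begin{equation}\label{sym}
\{c_1,\dots,c_M\}\text{ is invariant under rotation by }2\pi/m\text{ for some integer }m>p .
\end{equation}
This is no restriction if $a>1$, and central symmetry always suffices. The scaling of the problem leads to solutions of the form
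\begin{equation}\label{ansatz}
Z_j(t,\Gamma)=t^k\zeta_j(\Gamma t^{-\beta}),\qquad t>0 .
\end{equation}
The vorticity $\omega(t)$ is the sum of the images of $\d\Gamma$ under the maps $Z_j(t,\cdot)$. The velocity is $u=K*\omega$, where $K(z)\coloneqq iz/(2\pi|z|^2)$.

The spirals of Prandtl and Alexander belong to the limiting case $a=1/2$. Cie\'slak, Kokocki and O\.za\'nski characterized them as weak solutions of the Euler equations \cite{cko}, and proved a linear Kelvin--Helmholtz instability of the symmetric ones \cite{cko2}. Here we are interested in what this instability leads to. It can destroy the regularity of an analytic sheet in finite time \cite{moore,dr,co}, and Delort's theorem \cite{delort} then continues a one-signed vorticity, but only as a measure. Whether the sheet can be continued \emph{as a sheet} is a long-standing question. Computations suggest that it can \cite{krasny,ps}, while the work of Wu \cite{wu} indicates that the curves must then be rough. We use the following class.

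\begin{definition}\label{def}
A \emph{rectifiable self-similar solution} with data \eqref{data} is a family \eqref{ansatz}, with $\zeta_j\in H^1_\loc((0,\infty))$ and with the symmetry \eqref{sym} (that is, $\zeta_l=\ee^{2\pi i/m}\zeta_j$ when $c_l=\ee^{2\pi i/m}c_j$), such that:
\begin{enumerate}
\item[(a)] $Z_j(t,\cdot)\to Z_j^0$ as $t\to0^+$, uniformly on bounded sets of $\Gamma$.
\item[(b)] $u\in L^\infty_\loc([0,\infty);L^2_\loc(\R^2))$ is a weak solution of the 2D Euler equations, with the initial velocity induced by \eqref{data}.
\item[(c)] For $t>0$ we have $\p_\Gamma Z_j\neq0$ for a.e.\ $\Gamma$. Thus $\omega(t)=\gamma\,\HH^1$ on the union of the curves, where $\HH^1$ is length and
\[
\gamma(z)=\sum_{(l,\Gamma')\colon Z_l(t,\Gamma')=z}|\p_\Gamma Z_l(t,\Gamma')|^{-1}.
\]
The strength $\gamma$ is locally in $L^3(\HH^1)$ outside a set of at most $M$ points.
\item[(d)] For $t>0$, every $j$ and a.e.\ $\Gamma$, the principal value below exists at $z=Z_j(t,\Gamma)$, and
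\[
\pv\int K(z-z')\,\omega(t,\d z')=\frac1{\gamma(z)}\sum_{(l,\Gamma')\colon Z_l(t,\Gamma')=z}\frac{\p_tZ_l(t,\Gamma')}{|\p_\Gamma Z_l(t,\Gamma')|}.
\]
\end{enumerate}
\end{definition}

At a point that is covered once, (d) is exactly \eqref{BR}. Where strands overlap, it is \eqref{BR} for their mean velocity, weighted by strength.

Two opposite branches form a single sheet $Z(t,\Gamma)$, $\Gamma\in\R$, which is odd in $\Gamma$. We measure the distance of its profile $\zeta$ from the flat one by
\[
\NN_q(\zeta)\coloneqq\int_\R\Big(\Big|\frac{\zeta''}{\zeta'}\Big|^2+\Big|\lambda\frac{\zeta''}{\zeta'}-(q-1)\Big|^2\Big)\d\lambda .
\]
We set $\NN_q(\zeta)=\infty$ unless $\zeta\in H^2_\loc(\R)$ and $\zeta'$ never vanishes.

\begin{theorem}[Main result]\label{thm_main}
There is $c_0>0$ with the following property. For every sufficiently small real $\ve\ne0$ there are $q=1+(1-i)\ve+O(\ve^2)$ and odd functions $\zeta^\pm$ such that
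\[
Z(t,\Gamma)\coloneqq|t|^k\zeta^\pm(\Gamma|t|^{-\beta}),\qquad \pm t>0,\quad\Gamma\in\R,
\]
satisfies:
\begin{enumerate}
\item[(i)] For $t<0$ the sheet is an embedded real-analytic curve and a classical solution of \eqref{BR}.
\item[(ii)] As $t\to0$ from either side, $Z(t,\Gamma)$ tends to the two-branched logarithmic spiral $q^{-1}\operatorname{sgn}(\Gamma)|\Gamma|^q$.
\item[(iii)] For $t>0$ the two halves of the sheet form a rectifiable self-similar solution, and $u$ is a weak solution of the Euler equations on all of $\R\times\R^2$.
\item[(iv)] $\NN_q(\zeta^-)=O(\ve^2)$, whereas $\NN_q(\zeta^+)\ge c_0$.
\end{enumerate}
\end{theorem}

By (iv), the continuation is not a small perturbation of the flat sheet, however weak the singularity is. We obtain it from a result which holds for data of any size.

\begin{theorem}[Existence of self-similar sheets]\label{thm_ex}
All data \eqref{data} satisfying \eqref{sym} admit a rectifiable self-similar solution.
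\end{theorem}

To our knowledge, Theorem~\ref{thm_main} is the first example of an analytic vortex sheet that becomes singular and is then continued on curves. Theorem~\ref{thm_ex} includes the semi-infinite sheet of Kaden \cite{kaden,pullin78} for $1/2<\mu<1$, and the two-branched sheets of Pullin \cite{pullin89} for all $\mu>1/2$.

The closest earlier result is due to Shao, Wei and Zhang \cite{swz}. For $m$ equal and equally spaced rays, with $m$ sufficiently large, they construct $C^1$ algebraic spirals by perturbation, and they conjecture the same for all $m\ge2$. Their description of the solution is much finer than ours, but it does not reach the case of two branches, which is the one that arises from a single curve. Self-similar Euler flows with large data were constructed by Choi \cite{choi} and by Hou, Qin, Song and Zhang \cite{hqsz}, for vorticities that are functions. The second paper regularizes the kernel in similarity variables and applies Schauder's theorem, and so do we. The relation between \eqref{BR} and the Euler equations for rough curves is studied in \cite{lns}.

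We should say plainly what is not proved. We do not show that the curves are embedded for $t>0$, nor that they wind infinitely often, as the computations suggest. The singularity in Theorem~\ref{thm_main} is exactly self-similar, and it is not the curvature singularity of Moore \cite{moore}. We also do not decide whether the flat sheet itself has the second self-similar evolution seen numerically in \cite{pullin89,ps}.

The solution for $t<0$ is found in the manner of \cite{dr,co}: one constructs a solution that is instantly smoothed, and reverses time. For a single odd sheet, \eqref{BR} and \eqref{ansatz} give
\begin{equation}\label{profile}
\beta(q\zeta-\lambda\zeta')=\Big(\frac1{2\pi i}\,\pv\int_\R\frac{\d\lambda'}{\zeta(\lambda)-\zeta(\lambda')}\Big)^*,\qquad \lim_{\lambda\to\infty}\lambda^{-q}\zeta(\lambda)=\frac1q .
\end{equation}

\begin{proposition}[Nearly flat profiles]\label{prop_an}
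There are $c_0>0$ and a function $\sigma(\ve)=(1+i)\ve+O(\ve^2)$, defined for small real $\ve$, such that the following holds.
\begin{enumerate}
\item For $q=1+\sigma(\ve)$, problem \eqref{profile} has an odd real-analytic solution $\zeta_\ve$ with $\NN_q(\zeta_\ve)=O(\ve^2)$.
\item If $\zeta$ is odd, has the limit in \eqref{profile}, and $|q-1|^2+\NN_q(\zeta)\le2c_0$, then
\begin{equation}\label{chord}
|\zeta(\lambda)-\zeta(\lambda')|\ge c\,|\lambda-\lambda'|\,(1+|\lambda|+|\lambda'|)^{a-1}.
\end{equation}
If such a $\zeta$ also solves \eqref{profile} a.e., then $q-1=\sigma(\ve')$, where $2\ve'=\re(q-1)+\im q$.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm_main} follows from Theorem~\ref{thm_ex} and Proposition~\ref{prop_an}. Indeed, \eqref{BR} is preserved when complex conjugation is combined with time reversal. We therefore take $q\coloneqq1+\sigma(\ve)^*$ and $\zeta^-\coloneqq\zeta_\ve^*$, and we obtain $\zeta^+$ from Theorem~\ref{thm_ex} with $M=m=2$ and $c_{1,2}=\pm1/q$. This gives (i), (ii), and the first claims of (iii) and (iv).

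For bounded $t<0$, $\Gamma$ and $\Gamma'$, \eqref{chord} yields $|Z(t,\Gamma)-Z(t,\Gamma')|\ge c|\Gamma-\Gamma'|^2$. Hence the logarithmic energy of $\omega(t)$ is locally bounded up to $t=0$. The weak vorticity equation \eqref{weakvort} holds for $t<0$ by \eqref{BR}, and $\omega$ is weakly continuous at $t=0$. So \eqref{weakvort} holds for all times, which completes (iii).

Finally, suppose that $\NN_q(\zeta^+)<c_0$. Then $\zeta^+$ is injective by \eqref{chord}, and (d) shows that it solves \eqref{profile}. Thus $\sigma(\ve)^*=\sigma(\ve')$ with $\ve'=O(\ve^2)$. This is impossible for small $\ve\neq0$, and (iv) follows.

The difficulty in Theorem~\ref{thm_ex} is compactness. Solutions of the vortex blob regularization \cite{krasny} converge as measures \cite{lx}, but Kelvin--Helmholtz growth prevents any perturbative bound on the curves. We use topology instead. In similarity variables each branch is a trajectory of an autonomous planar field, so it cannot cross itself. The Dirichlet energy of an arc of a trajectory equals the circulation along that arc. By Green's theorem, each return of the branch to a given line therefore costs a bounded amount of energy. The number of returns is controlled by the length, which is only the square root of the energy, and so the estimate closes.

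We prove this estimate in Section~\ref{sec_pre}. In Section~\ref{sec_app} we construct the regularized spirals and control them at infinity, and in Section~\ref{sec_en} we bound their kinetic energy. Theorem~\ref{thm_ex} is proved in Section~\ref{sec_lim} and Proposition~\ref{prop_an} in Section~\ref{sec_an}. The appendix contains an inequality for triangles.

\section{Preliminaries}\label{sec_pre}

We identify $\C$ with $\R^2$ and denote the scalar product by a dot. We write $B(z,r)$ for an open disc and $B_R\coloneqq B(0,R)$. Constants $C,c>0$ may depend on the data and on fixed bounded sets, but never on the regularization parameter $\delta$.

\subsection{The Biot--Savart law}\label{sec_bs}

Let $\omega\ge0$ be a measure that is invariant under rotation by $2\pi/m$, with
\[
\mm\coloneqq\sup_{R\ge1}R^{-p}\omega(B_R)<\infty .
\]
Integrals against $\omega$ over the plane are understood as limits of integrals over $B_R$. For $|z'|\ge2|z|$ we have
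\[
\Big|\sum_{l=1}^mK(z-\ee^{2\pi il/m}z')\Big|=\frac{m|z|^{m-1}}{2\pi|z^m-z'^m|}\le\frac{C|z|^{m-1}}{|z'|^m}.
\]
Since $m>p$, for $R\ge1$ the velocity $u^\far$ induced by the part of $\omega$ outside $B_{4R}$ is well defined on $B_{2R}$, at a rate depending only on $\mm$ and $R$. It is harmonic there, and
\begin{equation}\label{far}
|u^\far|\le C\mm R^{p-1}\quad\text{on }B_{2R}.
\end{equation}

Let $G\coloneqq(2\pi)^{-1}\log|z|$. For $0<\delta\le1$ let $G_\delta$ and $K_\delta$ be the convolutions of $G$ and $K$ with a nonnegative radial mollifier supported in $B_\delta$. They agree with $G$ and $K$ outside $B_\delta$. Moreover $K_\delta$ is odd, $|K_\delta|\le|K|$, and $G\le G_\delta\le(2\pi)^{-1}\log(|z|+\delta)$. On $B_{2R}$ we have $K_\delta*\omega=i\nabla\psi$, where
\begin{equation}\label{psi}
\psi\coloneqq G_\delta*(1_{B_{4R}}\omega)+\psi^\far,\qquad \psi^\far(0)=0,
\end{equation}
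and $\psi^\far$ is bounded in $C^1$ by \eqref{far}.

We record two facts about a measure $\alpha\ge0$ on $B_{4R}$ of mass $|\alpha|$. First, a segment subtends an angle of at most $\pi$ from any point. Hence
\begin{equation}\label{seg}
\Big|\int_I(K_\delta*\alpha)\cdot\d l\Big|\le\frac{|\alpha|}2\quad\text{for every segment }I.
\end{equation}
Secondly, among the parallel lines that fill a strip of width $w\le1$ there is a line $L$ such that
\begin{equation}\label{line}
|G_\delta*\alpha|\le C|\alpha|\log(2/w)\quad\text{on }L\cap B_{2R}.
\end{equation}
This follows by averaging over $L$ the bound $|G_\delta(z-z')|\le C+\log^+(1/\operatorname{dist}(z',L))$, valid for $z\in L\cap B_{2R}$.

For a $C^1$ vector field $X$ supported in $B_{2R}$, the symmetrized form \cite{delort,schochet} is
\begin{equation}\label{form}
\BB_\omega(X)\coloneqq\frac12\iint_{B_{4R}^2}(X(z)-X(z'))\cdot K(z-z')\,\omega(\d z)\,\omega(\d z')+\int X\cdot u^\far\,\d\omega .
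\end{equation}
With $K_\delta$ in place of $K$, the right-hand side equals $\int X\cdot(K_\delta*\omega)\,\d\omega$. In both cases it is bounded by
\begin{equation}\label{formbound}
C\mm^2\big(R^{2p}\|\nabla X\|_\infty+R^{2p-1}\|X\|_\infty\big).
\end{equation}
The kernel in \eqref{form} is bounded, and it is continuous off the diagonal. Consequently, if $\omega_n\rightharpoonup\omega$ with $\mm$ bounded, if $\delta_n\to0$, and if $\omega$ has no atoms, then
\begin{equation}\label{formconv}
\int X\cdot(K_{\delta_n}*\omega_n)\,\d\omega_n\to\BB_\omega(X).
\end{equation}

If the logarithmic energy $\iint\log^+(1/|z-z'|)\,\d\omega\,\d\omega$ is locally finite, then $\omega$ has no atoms and $u=K*\omega\in L^2_\loc$, with a corresponding bound. Mollifying $\omega$ then shows that $\int u\otimes u:\nabla(i\nabla\varphi)=-\BB_\omega(\nabla\varphi)$ for $\varphi\in C_c^\infty$. Thus, if $\mm$ and the logarithmic energy are locally bounded in time, the weak form of the Euler equations follows from
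\begin{equation}\label{weakvort}
\int\varphi\,\d\omega(t)=\int\varphi\,\d\omega(0)+\int_0^t\BB_{\omega(\tau)}(\nabla\varphi)\,\d\tau,\qquad\varphi\in C_c^\infty(\R^2).
\end{equation}

\subsection{Trajectories of planar vector fields}

\begin{lemma}[Dirichlet energy of a trajectory]\label{lem_traj}
Let $Q$ be a closed square, and let $V\in C^1(Q;\R^2)$ satisfy
\begin{equation}\label{hypA}
\int_Q|\operatorname{curl}V|\le A,\qquad\Big|\int_IV\cdot\d l\Big|\le A\quad\text{for all segments }I\subset Q .
\end{equation}
Let $z\colon[s_0,\infty)\to Q$ be an injective solution of $\dot z=V(z)$, with $z(s_0)\in\p Q$ and $z(s)\notin\p Q$ for $s>s_0$. Then, with an absolute constant $C$,
\begin{equation}\label{holder}
|z(s)-z(s')|^2\le CA|s-s'|\quad\text{for all }s,s'\ge s_0 .
\end{equation}
If moreover $z([s_1,\infty))$ has diameter at least $w>0$, then
\begin{equation}\label{dirichlet}
\int_{s_0}^{s_1}|\dot z|^2\,\d s\le C\Big(A+\frac{A^2(s_1-s_0)}{w^2}\Big).
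\end{equation}
\end{lemma}

\begin{proof}
The energy $\int|\dot z|^2\,\d s$ of an arc of the trajectory equals $\int V\cdot\d l$ along that arc. If at most five segments complete the arc to a Jordan curve in $Q$, then Green's theorem and \eqref{hypA} bound its energy by $6A$.

We take the axes parallel to the sides of $Q$. For \eqref{holder} we may assume that $s_0<s<s'$, and that the first coordinates of $z(s)$ and $z(s')$ differ by $r\ge|z(s)-z(s')|/2$. Consider the vertical lines through these two points. Some subarc joins the two lines and otherwise lies strictly between them. It can be closed along the two lines and the bottom side of $Q$. Hence $r^2\le6A|s-s'|$ by the Cauchy--Schwarz inequality.

For \eqref{dirichlet}, denote the left-hand side by $D$. We may assume that the first coordinate of $z([s_1,\infty))$ covers an interval $J$ of length $w/2$. For $x\in J$ let $L_x$ be the vertical line with abscissa $x$, and let $n(x)$ be the number of times in $[s_0,s_1]$ at which $z\in L_x$. The integral of $n$ is at most the length of the arc, so
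\[
\int_Jn(x)\,\d x\le\big((s_1-s_0)D\big)^{1/2}.
\]
Suppose that $n(x)<\infty$, and follow the trajectory until its first visit to $L_x$ at a time $s\ge s_1$. The visits to $L_x$ cut this curve into at most $n(x)+1$ arcs. The first arc can be closed along the boundary of one of the two rectangles into which $L_x$ divides $Q$. Every other arc can be closed by one segment of $L_x$. Thus $D\le6A(n(x)+1)$. Averaging over $J$ gives
\[
D\le6A+12Aw^{-1}\big((s_1-s_0)D\big)^{1/2},
\]
which implies \eqref{dirichlet}.
\end{proof}

\section{The regularized spirals}\label{sec_app}

\subsection{Construction}

Fix $\delta\in(0,1)$ and let $\Lambda\coloneqq1/\delta$. We look for curves $\zeta_j^\delta\colon(0,\Lambda]\to\C$ such that
\begin{equation}\label{approx}
-\beta\lambda\,\p_\lambda\zeta_j^\delta=(K_\delta*\Omega^\delta)(\zeta_j^\delta)-k\zeta_j^\delta,\qquad\zeta_j^\delta(\Lambda)=c_j\Lambda^q,
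\end{equation}
where $\Omega^\delta$ is the sum of the images of $\d\lambda$ under the maps $\zeta_j^\delta$.

Consider the convex, weakly compact set of nonnegative measures of mass $M\Lambda$ on $\overline{B_\rho}$ that are invariant under rotation by $2\pi/m$. Insert such a measure in place of $\Omega^\delta$ and solve \eqref{approx}. In the variable $s=-\beta^{-1}\log\lambda$ we have $\frac{\d}{\d s}|\zeta_j|\le M\Lambda\|K_\delta\|_\infty-\mu|\zeta_j|$, so the solutions stay in $\overline{B_\rho}$ if $\rho=\rho(\delta)$ is large. They are symmetric and depend continuously on the measure. Schauder's theorem therefore gives a symmetric solution of \eqref{approx}.

We return to physical variables by setting
\[
Z_j^\delta(t,\Gamma)\coloneqq t^k\zeta_j^\delta(\Gamma t^{-\beta}),\qquad0<\Gamma\le\Lambda_t\coloneqq\Lambda t^\beta .
\]
Let $\omega^\delta(t)$ be the corresponding vorticity, and let $u^\delta(t)\coloneqq K_{\delta t^\mu}*\omega^\delta(t)$. Since $k+k^*=\beta+1$, equation \eqref{approx} gives both
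\begin{equation}\label{two}
\p_tZ_j^\delta=u^\delta(t,Z_j^\delta)\quad\text{and}\quad-\beta\Gamma\,\p_\Gamma Z_j^\delta=V_t(Z_j^\delta),\qquad V_t(z)\coloneqq t\,u^\delta(t,z)-kz .
\end{equation}
So, at a fixed time, each branch is a trajectory of $V_t$, traversed as $\Gamma$ decreases. The map $z\mapsto t^kz$ takes trajectories of $V_1$ to trajectories of $V_t$. As $\operatorname{div}V_t=-2\mu<0$, there are no periodic orbits, and every nonconstant trajectory is injective.

\subsection{Bounds on the vorticity}

Let $\omega_0^L$ be the vorticity of the part $0<\Gamma<L$ of the data \eqref{data}.

\begin{lemma}\label{lem_mass}
For all $t,R>0$ we have $\omega^\delta(t,B_R)\le C(R^p+t^\beta)$. For $t\le1$ and $\varphi\in C^2_c(B_R)$,
\begin{equation}\label{close}
\Big|\int\varphi\,\d\omega^\delta(t)-\int\varphi\,\d\omega_0^{\Lambda_t}\Big|\le C_R\,t\,\|\varphi\|_{C^2}.
\end{equation}
\end{lemma}

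\begin{proof}
The particle with label $\Gamma$ starts from $c_j\Gamma^q$ at the time when $\Lambda_t=\Gamma$. Hence the first equation in \eqref{two} gives
\begin{equation}\label{weakapp}
\int\varphi\,\d\omega^\delta(t)=\int\varphi\,\d\omega_0^{\Lambda_t}+\int_0^t\!\!\int u^\delta\cdot\nabla\varphi\,\d\omega^\delta(\tau)\,\d\tau .
\end{equation}
Let $\mm(t)$ be the quantity $\mm$ for $\omega^\delta(t)$. It is bounded on $(0,1]$ for fixed $\delta$. For $R\ge1$ take $\varphi(z)=\varphi_1(z/R)$, where $1_{B_1}\le\varphi_1\le1_{B_2}$. By \eqref{formbound} and the inequality $2p-2\le p$, we obtain
\[
\mm(t)\le C+C\int_0^t\mm(\tau)^2\,\d\tau,\qquad t\le1 .
\]
Thus $\mm\le C$ on a time interval that does not depend on $\delta$. The first claim follows from the scaling relation $\omega^\delta(\tau t,B_{\tau^\mu R})=\tau^\beta\omega^\delta(t,B_R)$, because $\beta=p\mu$. The second follows from \eqref{weakapp} and \eqref{formbound}.
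\end{proof}

By Lemma~\ref{lem_mass}, \eqref{far} and \eqref{seg}, on each fixed square the fields $u^\delta(t)$ and $V_t$ satisfy \eqref{hypA}, with a constant that is uniform in $\delta$ and $t\le1$.

\subsection{The far field}

The orbits of the linear field $-kz$ are the spirals $\{z\ee^{-k\tau}\colon\tau\in\R\}$, and the initial sheets are among them. For small $t$ the field $V_t$ need not be pointwise close to $-kz$, but its trajectories are close to these orbits.

\begin{lemma}\label{lem_dir}
Let $\mathcal A\subset\C\setminus\{0\}$ be a compact annulus and let $\eta>0$. There is $t_1>0$ such that the following holds for $t\le t_1$ and all $\delta$. If an arc of a trajectory of $V_t$ runs in $\mathcal A$ from $z$ to $z'$, then
\[
z'=z\,\ee^{-k\tau+\vartheta}\quad\text{for some }\tau\ge0\text{ and }|\vartheta|\le\eta .
\]
\end{lemma}

\begin{proof}
Fix a small $r>0$. Consider first an arc that starts at $z_0\in\mathcal A$, stays in $\overline{B(z_0,r)}$, and ends at $z_1$. Let $e\coloneqq-kz_0$, so that $-kz=e+O(r)$ on $B(z_0,4r)$. We claim that, if $t$ is small in terms of $r$,
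\begin{equation}\label{local}
z_1-z_0=\tau e+O(r^2)\quad\text{for some }\tau\ge0 .
\end{equation}

Suppose that the component of $z_1-z_0$ orthogonal to $e$ has size $w>2r^2$. By \eqref{line} there are two lines parallel to $e$, lying between $z_0$ and $z_1$ and within $r^2$ of these points respectively, on which the stream function \eqref{psi} of $u^\delta(t)$ is $O(\log(1/r))$. Some subarc joins the two lines and otherwise lies strictly between them. We close it to a Jordan curve in $B(z_0,4r)$, using a segment of each line and one segment orthogonal to $e$ that lies outside $\overline{B(z_0,r)}$.

The flux of $V_t$ through the subarc is zero. So its flux through the three segments is $O(r^2)$, by the divergence theorem. The contribution of $tu^\delta$ is $t$ times the difference of the stream function at the ends of the subarc, which is $O(t\log(1/r))$. The contribution of $-kz$ is $\pm|e|w+O(r^2)$. Hence $w=O(r^2)$.

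Suppose next that $(z_1-z_0)\cdot e=-|e|w$ with $w>0$. We repeat the construction with the two lines through $z_0$ and $z_1$ that are orthogonal to $e$, and we use circulation in place of flux. The circulation of $V_t$ along the subarc is nonnegative. By Green's theorem, and by \eqref{hypA} for $u^\delta(t)$, it equals $-|e|w+O(r^2)+O(t)$. So again $w=O(r^2)$, and \eqref{local} is proved.

Now cut the given arc into $n$ pieces, each ending when it first reaches the distance $r$ from its starting point, except possibly the last one. By \eqref{local}, $\log z$ changes along each piece by $-k\tau+O(r^2)$ with $\tau\ge0$. For all pieces but the last, $\tau\ge cr$. Since $\log|z|$ is bounded on $\mathcal A$ and $\mu>0$, we get $n\le C/r$. The total error is therefore $O(r)$.
\end{proof}

We apply the lemma to $\mathcal A=\{1\le|z|\le2\}$ and rescale. This gives $R_0$ such that
\begin{equation}\label{trap}
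\text{no trajectory of }V_t\text{ passes from }\p B_R\text{ to }\p B_{2R}\text{ if }R\ge R_0t^\mu .
\end{equation}

\begin{lemma}\label{lem_far}
For every $\eta>0$ there is $\lambda_\eta$, independent of $\delta$, such that
\[
|\lambda^{-q}\zeta_j^\delta(\lambda)-c_j|\le\eta\quad\text{for }\lambda_\eta\le\lambda\le\Lambda .
\]
Moreover, $|\zeta_j^\delta(\lambda)|\le C(1+\lambda)^a$ on $(0,\Lambda]$ for all small $\delta$.
\end{lemma}

\begin{proof}
The second claim follows from the first and \eqref{trap}. To prove the first, let $S_j$ be the $j$-th initial spiral. We may assume that $\eta<|c_j|/2$ and $\eta<\operatorname{dist}(c_j,S_l)$ for all $l\ne j$.

Suppose that the claim fails. Then there are $\delta_n$ for which the largest $\lambda_n$ with
\[
\max_j|\lambda_n^{-q}\zeta_j^{\delta_n}(\lambda_n)-c_j|=\eta
\]
tends to infinity. Let $t_n\coloneqq\lambda_n^{-1/\beta}\to0$ and $Z_{j,n}\coloneqq Z_j^{\delta_n}(t_n,\cdot)$. These curves are defined on $(0,L_n]$, where $L_n\ge1$, and $|\Gamma^{-q}Z_{j,n}(\Gamma)-c_j|\le\eta$ for $\Gamma\ge1$. Along a subsequence, $L_n\to L\in[1,\infty]$ and $Z_{j,n}(1)\to c_j'$, with $\max_j|c_j'-c_j|=\eta$.

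Passing to a further subsequence, let $\alpha_j^-$ and $\alpha_j^+$ be the weak limits of the vorticity carried by $Z_{j,n}$ on $\{\Gamma<1\}$ and on $\{\Gamma\ge1\}$. By \eqref{trap} and Lemma~\ref{lem_dir}, $\alpha_j^-$ has mass one, and
\[
\operatorname{supp}\alpha_j^-\subset\{0\}\cup\{c_j'\ee^{-k\tau}\colon\tau\ge0\},\qquad\operatorname{supp}\alpha_j^+\subset\{c_j'\ee^{k\tau}\colon\tau\ge0\}.
\]
On the other hand, \eqref{close} gives $\sum_j(\alpha_j^-+\alpha_j^+)=\omega_0^L$. Hence each $S_j$ is the orbit through some $c_l'$, and $l=j$ by the choice of $\eta$. We can thus write $c_j'=c_j\Gamma_j^q$ with $\Gamma_j>0$.

The measure $\omega_0^L$ has no atoms, so $\alpha_j^-$ is its restriction to the part $\Gamma\le\Gamma_j$ of $S_j$. Comparing masses gives $\min(\Gamma_j,L)=1$. If $L<\infty$, then Lemma~\ref{lem_dir}, applied to the arc that starts at $Z_{j,n}(L_n)=c_jL_n^q$, also gives $\Gamma_j\le L$. Therefore $\Gamma_j=1$ and $c_j'=c_j$ for every $j$, a contradiction.
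\end{proof}

\section{The energy bound}\label{sec_en}

By Lemma~\ref{lem_far} there is $t_0\in(0,1]$ such that, for $t\le t_0$ and small $\delta$,
\begin{equation}\label{annuli}
|Z_j^\delta|\le C\quad\text{for }\Gamma\le1,\qquad
0.9\le\frac{|Z_j^\delta|}{|c_j|\Gamma^a}\le1.1\quad\text{for }1\le\Gamma\le\Lambda_t .
\end{equation}

\begin{lemma}\label{lem_en}
There is $C$ such that, for $t\le t_0$ and all $\delta$ that are small enough in terms of $t$,
\[
\iint_{B_1\times B_1}\log^+\frac1{|z-z'|+\delta}\;\omega^\delta(t,\d z)\,\omega^\delta(t,\d z')\le C .
\]
\end{lemma}

\begin{proof}
We omit $\delta$ and $t$ from the notation for $Z_j$, $u$ and $\omega$. Choose a smooth, compactly supported $\chi$, with $0\le\chi\le1$, which equals one on a disc containing $B_1$ and all the points $Z_j(\Gamma)$ with $\Gamma\le2$. By \eqref{annuli} there is a fixed $\Gamma_1$ such that $\nabla\chi(Z_j(\Gamma))\neq0$ only for $2\le\Gamma\le\Gamma_1/2$. Let $Q$ be a fixed square whose interior contains all $Z_j(\Gamma)$ with $\Gamma\le\Gamma_1$. Let $\psi$ be the stream function \eqref{psi} of $u$, on a disc containing $Q$ and $\operatorname{supp}\chi$.

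\emph{Step 1. The length of the arcs.} If $\delta$ is small, each branch starts outside $Q$. By \eqref{annuli}, its last visit to $\p Q$ occurs at a label between $\Gamma_1$ and $C$. Since $0.9\cdot2^a>1.1$, the part $\Gamma\le2$ of the branch has diameter at least $c$. So \eqref{dirichlet}, with $s=-\beta^{-1}\log\Gamma$, gives
\begin{equation}\label{length}
\int_2^{\Gamma_1}|\p_\Gamma Z_j|^2\,\d\Gamma\le C .
\end{equation}

\emph{Step 2. We show that $|\psi(z)|\le C$ if $z=Z_j(\Gamma)$ and $2\le\Gamma\le\Gamma_1/2$.} By \eqref{annuli} we have $|Z_j(\Gamma_1)-z|\ge c_1$ for a constant $c_1\in(0,1)$. Follow the branch from $z$, with $\Gamma$ increasing, until it first reaches the distance $c_1t$ from $z$. Along this arc $V_t$ is tangent, so
\[
t\,\d\psi=tu\cdot(i\,\d Z)=kZ\cdot(i\,\d Z)=kz\cdot(i\,\d Z)+O(t)\,|\d Z| .
\]
By \eqref{length}, the oscillation of $\psi$ on the arc is bounded by $C$. It remains to find one point of the arc at which $\psi$ is bounded.

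By \eqref{close} we have $\omega(B(z,r))\le C(r+tr^{-2})\le Cr$ for $t^{1/3}\le r\le2$. Hence the vorticity outside $B(z,2t^{1/3})$ makes a bounded contribution to $\psi$ on $B(z,t)$. The vorticity inside has mass at most $Ct^{1/3}$. The arc crosses a strip of width $c_1t$, so by \eqref{line} it contains a point where the contribution of this mass is at most $Ct^{1/3}\log(C/t)\le C$.

\emph{Step 3.} We integrate by parts in $\Gamma$, using the second equation in \eqref{two} and the identity $\nabla\psi\cdot u=0$. This gives
\[
\beta\int\chi\psi\,\d\omega=\int\nabla(\chi\psi)\cdot V_t\,\d\omega=-\int\chi\,kz\cdot\nabla\psi\,\d\omega+\int\psi\,\nabla\chi\cdot V_t\,\d\omega .
\]
The first term on the right equals $-\int(i\chi kz)\cdot u\,\d\omega$, which is bounded by \eqref{formbound}. The second is bounded by Steps 1 and 2. Thus $\int\chi\psi\,\d\omega\ge-C$. The lemma follows from \eqref{psi} and the upper bound for $G_\delta$.
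\end{proof}

\section{Proof of the existence theorem}\label{sec_lim}

\subsection{The limit curves}

We apply Lemma~\ref{lem_traj} to $V_1$, on squares that contain the arcs $\zeta_j^\delta((0,L])$, $L\ge1$. By \eqref{holder} and Lemma~\ref{lem_far}, along a sequence $\delta\to0$ we have $\zeta_j^\delta\to\zeta_j$ locally uniformly on $(0,\infty)$. The limits are symmetric and satisfy the bounds of Lemma~\ref{lem_far}, which gives (a). Also $\omega^\delta(t)\rightharpoonup\omega(t)$ for every $t>0$.

By Lemma~\ref{lem_en}, the logarithmic energy of $\omega(t)$ in $B_1$ is bounded for $t\le t_0$. By scaling, it is bounded on every disc and every bounded time interval. In particular $\omega(t)$ has no atoms. Using \eqref{formbound} and \eqref{formconv}, we pass to the limit in \eqref{weakapp} and obtain \eqref{weakvort}. This proves (b).

By self-similarity it suffices to prove (c) and (d) at $t=1$. We write $\Omega\coloneqq\omega(1)$. As $\Omega$ has no atoms, $\zeta_j$ is not constant on any interval. So, for each $\lambda>0$, the diameter of $\zeta_j^\delta((0,\lambda])$ stays bounded below as $\delta\to0$. Now \eqref{dirichlet} shows that $\zeta_j^\delta$ is bounded in $H^1_\loc((0,\infty))$. Hence $\zeta_j\in H^1_\loc((0,\infty))$, and the derivatives converge weakly.

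\subsection{The weak Birkhoff--Rott equation}

We need a bound as $\lambda\to0$. Choose an accumulation point $P_j^\delta$ of $\zeta_j^\delta(\lambda)$ as $\lambda\to0$. We may assume that $P_j^\delta\to P_j$. Let $0<w\le1$. If $\lambda\le1$ and $|\zeta_j^\delta(\lambda)-P_j^\delta|\ge w$, then $\zeta_j^\delta((0,\lambda])$ has diameter at least $w$, and \eqref{dirichlet} gives
\[
\int_\lambda^1\lambda'\,|\p_\lambda\zeta_j^\delta(\lambda')|^2\,\d\lambda'\le Cw^{-2}\log(2/\lambda).
\]
Summing over dyadic intervals, we obtain for $\ell\le1$ and small $\delta$ that
\begin{equation}\label{tail}
\int_0^\ell1_{\{|\zeta_j^\delta-P_j|>2w\}}\,|\lambda\,\p_\lambda\zeta_j^\delta|^2\,\d\lambda\le Cw^{-2}\,\ell\log(2/\ell).
\end{equation}
By lower semicontinuity the same bound holds for $\zeta_j$.

Let $E\coloneqq\R^2\setminus\{P_1,\dots,P_M\}$. On $E$ we define $f$ as the density, with respect to $\Omega$, of the sum of the images of the measures
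\[
\p_tZ_j(1,\lambda)\,\d\lambda=(k\zeta_j-\beta\lambda\zeta_j')\,\d\lambda
\]
under the maps $\zeta_j$. By \eqref{tail} and Jensen's inequality, $f\in L^2_\loc(E;\Omega)$. For $X\in C^1_c(E)$, equation \eqref{approx} gives
\[
\sum_j\int_0^\Lambda X(\zeta_j^\delta)\cdot(k\zeta_j^\delta-\beta\lambda\,\p_\lambda\zeta_j^\delta)\,\d\lambda=\int X\cdot(K_\delta*\Omega^\delta)\,\d\Omega^\delta .
\]
On the left, large $\lambda$ do not contribute, by Lemma~\ref{lem_far}, and small $\lambda$ contribute uniformly little, by \eqref{tail}. Using \eqref{formconv} on the right, we arrive at
\begin{equation}\label{weakBR}
\int X\cdot f\,\d\Omega=\BB_\Omega(X),\qquad X\in C^1_c(E).
\end{equation}

\subsection{The strength of the sheet}

We now prove (c), by adapting the symmetrization of Melnikov and Verdera \cite{mv}. Let $\chi\in C_c^\infty(E)$ with $0\le\chi\le1$, and let $\Omega_1\coloneqq\chi\Omega$. Using primes for values at $z'$, we have
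\[
\chi^2X-\chi'^2X'=\chi\chi'(X-X')+(\chi-\chi')(\chi X+\chi'X').
\]
Hence \eqref{weakBR}, applied to $\chi^2X$, shows that for every $C^1$ field $X$
\begin{equation}\label{locBR}
\frac12\iint(X-X')\cdot K(z-z')\,\d\Omega_1\,\d\Omega_1=\int X\cdot f_1\,\d\Omega_1 ,
\end{equation}
where
\[
f_1(z)\coloneqq\chi(z)f(z)-\int(\chi(z)-\chi(z'))K(z-z')\,\Omega(\d z').
\]
The last integral is bounded on $\operatorname{supp}\chi$, so $f_1\in L^2(\Omega_1)$.

For $r>0$ we take $X\coloneqq K^r*\Omega_1$, where $K^r(z)\coloneqq iz/(2\pi(|z|^2+r^2))$. Then the left-hand side of \eqref{locBR} and $\|X\|^2_{L^2(\Omega_1)}$ are both triple integrals of bounded functions with respect to $\Omega_1$. We average their integrands over the permutations of the three points. In the notation of Lemma~\ref{lem_tri} this gives $\tilde T/(24\pi^2)$ and $T/(12\pi^2)$ respectively. That lemma yields
\[
\frac12\|X\|_{L^2(\Omega_1)}^2+\frac1{8\pi^2}\iiint\frac{r^4}{\Pi}\,\d\Omega_1\,\d\Omega_1\,\d\Omega_1\le\|X\|_{L^2(\Omega_1)}\|f_1\|_{L^2(\Omega_1)} .
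\]
If two of the points lie within the distance $r$ of the third, then $\Pi\le Cr^6$. Therefore
\begin{equation}\label{density}
\int\Big(\frac{\Omega_1(B(z,r))}r\Big)^2\,\Omega_1(\d z)\le C\|f_1\|^2_{L^2(\Omega_1)}\quad\text{for all }r>0 .
\end{equation}

If $\zeta_j'(\lambda)=0$, then $\Omega(B(z,r))/r\to\infty$ as $r\to0$ at $z=\zeta_j(\lambda)$. By \eqref{density} and Fatou's lemma, and since $\Omega$ does not charge the points $P_j$, such $\lambda$ form a null set. The area formula now gives $\Omega=\gamma\HH^1$ on the union of the curves, with $\gamma$ as in (c). It also identifies $f$ with the right-hand side of (d).

Thus $\Omega$ is a rectifiable measure. Such a measure has a tangent line almost everywhere \cite[Theorem~2.83]{afp}: for $\Omega$-a.e.\ $z$ there is a line $\mathcal T$ through the origin such that
\begin{equation}\label{tangent}
r^{-1}\Omega(z+r\,\cdot\,)\rightharpoonup\gamma(z)\,\HH^1|_{\mathcal T}\quad\text{as }r\to0,\qquad0<\gamma(z)<\infty .
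\end{equation}
Applying Fatou's lemma to \eqref{density} once more, we get $\int\chi^3\gamma^3\,\d\HH^1<\infty$. This proves (c).

\subsection{The principal value}

Let $z\in E$ be a Lebesgue point of $f$ with respect to $\Omega$ at which \eqref{tangent} holds. Then $\Omega(B(z,\rho))\le C_z\rho$ for $\rho\le1$. We set
\[
u_\rho(y)\coloneqq\int_{|z'-z|\ge\rho}K(y-z')\,\Omega(\d z').
\]
Fix $L\ge2$, a unit vector $e$, and a nonzero radial function $\varphi\ge0$ in $C_c^1(B_1)$. We use \eqref{weakBR} with $X=e\,\varphi((\cdot-z)/r)$, and divide by $\int\varphi((\cdot-z)/r)\,\d\Omega$, which is comparable to $r$. The left-hand side tends to $e\cdot f(z)$ as $r\to0$.

On the right we split $\Omega$ into its parts inside and outside $B(z,Lr)$. By \eqref{tangent}, the interaction of the inner part with itself tends to a multiple of
\[
\iint_{(\mathcal T\cap B_L)^2}(\varphi(x)-\varphi(x'))\,e\cdot K(x-x')\,\d\HH^1\d\HH^1 .
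\]
This vanishes, because the integrand is odd under $(x,x')\mapsto(-x,-x')$. The outer part contributes an average of $e\cdot u_{Lr}$ over $B(z,r)$. On that disc, the linear growth of $\Omega$ at $z$ gives
\[
|u_{Lr}(y)-u_{Lr}(z)|\le C_z/L+O(r).
\]
Consequently $\limsup_{\rho\to0}|u_\rho(z)-f(z)|\le C_z/L$. As $L$ is arbitrary, this proves (d), and the proof of Theorem~\ref{thm_ex} is complete.

\section{Nearly flat profiles}\label{sec_an}

In this section we prove Proposition~\ref{prop_an}. We write $q=1+\sigma$ and $\la\coloneqq(1+|\lambda|^2)^{1/2}$.

\subsection{Reformulation}

For $b\in\{0,1/4\}$ let $Y_b$ be the space of $F\in L^2(\R;\C)$ with $\ee^{b|\xi|}\hat F\in L^2$. For $b=1/4$ these are the functions that are holomorphic in the strip $|\im\lambda|<b$ and bounded in $L^2$ on its horizontal lines. Let $X_b$ be the space of odd $v_1$ with $v_1,\lambda v_1\in Y_b$. Given $(\sigma,v_1)\in\C\times X_b$, we define
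\[
v\coloneqq\frac{\sigma\lambda}{1+\lambda^2}+v_1,\qquad g\coloneqq\frac\sigma2\log(1+\lambda^2)-\int_0^\infty v_1(\lambda+y)\,\d y,\qquad\zeta\coloneqq\int_0^\lambda\ee^{g}.
\]
Then $\zeta$ is odd, $\zeta''/\zeta'=v$, and $\lambda^{-q}\zeta\to1/q$. Conversely, every odd $\zeta$ with this limit and with $\NN_q(\zeta)<\infty$ arises in this way for $b=0$. The quantities $|\sigma|^2+\NN_q(\zeta)$ and $|\sigma|^2+\|v_1\|_{X_0}^2$ are comparable.

Suppose that $d\coloneqq|\sigma|+\|v_1\|_{X_b}$ is small. Let $\lambda,\lambda'$ lie on the same horizontal line, and put $N\coloneqq\la+\langle\lambda'\rangle$. We have $\zeta(\lambda)-\zeta(\lambda')=(\lambda-\lambda')h(\lambda,\lambda')$, where $h$ is the mean of $\ee^g$ over the segment $[\lambda',\lambda]$. At a point $y$ of this segment,
\[
|N^{-\sigma}\ee^{g(y)}-1|\le Cd\,(N/\langle y\rangle)^{1/2},
\]
and the mean of $(N/\langle y\rangle)^{1/2}$ over the segment is bounded. Hence
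\begin{equation}\label{hbound}
|N^{-\sigma}h-1|\le Cd ,
\end{equation}
which proves \eqref{chord}.

Both sides of the equation in \eqref{profile} are odd, so that equation is equivalent to its derivative. The derivative along the curve of a Cauchy integral is the Cauchy integral of the derivative of its density. Here the density is $1/\zeta'$, so
\[
\p_\lambda\,\pv\!\int\frac{\d\lambda'}{\zeta(\lambda)-\zeta(\lambda')}=-\ee^{g(\lambda)}\,\pv\!\int\frac{v(\lambda')\,\ee^{-g(\lambda')}}{\zeta(\lambda)-\zeta(\lambda')}\,\d\lambda' .
\]
Let $F^\sharp(\lambda)\coloneqq F(\lambda^*)^*$, and define $h^\sharp$ from $g^\sharp$ in the same way as $h$ from $g$. Then \eqref{profile} becomes
\begin{equation}\label{Feq}
\mathcal F(\sigma,v_1)\coloneqq\beta(\sigma-\lambda v)+\frac i{2\pi}\,\pv\!\int\frac{\kappa(\lambda,\lambda')\,v^\sharp(\lambda')}{\lambda-\lambda'}\,\d\lambda'=0 ,
\end{equation}
where the integral is taken over the horizontal line through $\lambda$, and
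\[
\kappa(\lambda,\lambda')\coloneqq\frac{\ee^{-g(\lambda)+g^\sharp(\lambda)-g^\sharp(\lambda')}}{h^\sharp(\lambda,\lambda')} .
\]

\begin{lemma}
The map $\mathcal F$ is real-analytic from a neighbourhood of $0$ in $\C\times X_b$ to the even functions in $Y_b$.
\end{lemma}

\begin{proof}
We treat $(\sigma,v_1)$ and $(\sigma^*,v_1^\sharp)$ as independent complex variables. The expression \eqref{Feq} is holomorphic in them, and for $b>0$ also in $\lambda$. It is even in $\lambda$. So it suffices to bound it in $L^2$ on each horizontal line, uniformly for small $d$. This is clear for $\sigma-\lambda v=\sigma/(1+\lambda^2)-\lambda v_1$.

For the integral we use $\|\la^{1/4}v^\sharp\|_{L^2}\le Cd$. By \eqref{hbound} we have $|\kappa|\le CN^{Cd}$. The Hilbert transform $H$ is bounded on $L^2(\la^{1/2}\d\lambda)$, so $\kappa(\lambda,\lambda)Hv^\sharp$ is bounded in $L^2$. It remains to show that the kernel
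\[
\langle\lambda'\rangle^{-1/4}\,\frac{|\kappa(\lambda,\lambda')-\kappa(\lambda,\lambda)|}{|\lambda-\lambda'|}
\]
defines a bounded operator on $L^2$.

Where $|\lambda-\lambda'|\ge\la/2$, the kernel is at most $CN^{Cd-1}\langle\lambda'\rangle^{-1/4}$, which is square integrable in both variables together. Where $|\lambda-\lambda'|<\la/2$, the Cauchy--Schwarz inequality bounds the oscillation of $g^\sharp$ on $[\lambda',\lambda]$ by $Cd\,(|\lambda-\lambda'|/\la)^{1/2}$. There the kernel is at most $C\la^{Cd-3/4}|\lambda-\lambda'|^{-1/2}$, and Schur's test applies.
\end{proof}

\subsection{The linearization}

The derivative of $\mathcal F$ at the origin maps $(\sigma,v_1)$ to $\sigma-\lambda v+\frac i2Hv^*$. For a complex quantity $F$ we write $F_\pm\coloneqq\re F\pm\im F$. In these components the derivative decouples into
\[
\sigma_\pm-\lambda v_\pm\pm\tfrac12Hv_\pm .
\]
Write $v_\pm(\lambda)=\int_0^\infty\phi_\pm(\xi)\sin(\lambda\xi)\,\d\xi$. This identifies $\C\times X_b$ with the pairs of real functions such that $\ee^{b\xi}\phi_\pm\in H^1(0,\infty)$, and it gives $\sigma_\pm=\phi_\pm(0)$. Since $H\sin=-\cos$, the two components become
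\[
-\int_0^\infty\big(\phi_\pm'\pm\tfrac12\phi_\pm\big)\cos(\lambda\xi)\,\d\xi .
\]

The two signs correspond to the decaying and the growing Kelvin--Helmholtz modes. Because $b<1/2$, the map $\phi\mapsto(\phi'+\phi/2,\ \phi(0))$ is an isomorphism from the weighted $H^1$ space onto the product of the weighted $L^2$ space and $\R$. The map $\phi\mapsto\phi'-\phi/2$ is an isomorphism onto the weighted $L^2$ space. Therefore
\[
(\sigma,v_1)\mapsto(\mathcal F(\sigma,v_1),\ \sigma_+)
\]
is a local analytic diffeomorphism at the origin, for both values of $b$.

It follows that, for small $\ve$, there is exactly one small solution of $\mathcal F=0$ with $\sigma_+=2\ve$. It has size $O(\ve)$. To first order it is given by $\phi_+=2\ve\,\ee^{-\xi/2}$ and $\phi_-=0$, so $\sigma=(1+i)\ve+O(\ve^2)$. Existence for $b=1/4$ gives part (1) of Proposition~\ref{prop_an}, and uniqueness for $b=0$ gives part (2).

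\section{Appendix}

Consider three distinct points of the plane, and let $r>0$. At each of the points, let $x$ and $y$ be the vectors pointing to the other two. Summing over the three points, we set
\[
T\coloneqq\sum\frac{x\cdot y}{(|x|^2+r^2)(|y|^2+r^2)},\qquad
\tilde T\coloneqq\sum\Big(\frac{x\cdot y}{(|x|^2+r^2)|y|^2}+\frac{x\cdot y}{|x|^2(|y|^2+r^2)}\Big).
\]
Let $L_1,L_2,L_3$ be the squared side lengths of the triangle, and let $\Pi\coloneqq\prod_l(L_l+r^2)$.

\begin{lemma}\label{lem_tri}
We have $\tilde T\ge T+3r^4/\Pi$.
\end{lemma}

\begin{proof}
Let $S\coloneqq L_1+L_2+L_3$ and
\[
W\coloneqq2(L_1L_2+L_2L_3+L_3L_1)-L_1^2-L_2^2-L_3^2 .
\]
By Heron's formula, $W$ is sixteen times the squared area, so $W\ge0$. At the vertex opposite the third side, $2x\cdot y=L_1+L_2-L_3$. This gives
\[
\Pi\,T=\tfrac12W+\tfrac12r^2S .
\]
With $M_1\coloneqq L_1(L_2+L_3)-(L_2-L_3)^2$, and $M_2,M_3$ defined cyclically, it also gives
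\[
\tilde T=\frac1{2L_1L_2L_3}\sum_l\frac{L_lM_l}{L_l+r^2}.
\]
Expanding, we find
\[
\sum_lM_l=2W,\qquad\sum_lL_lM_l=6L_1L_2L_3,\qquad\sum_lL_l(S-L_l)M_l=L_1L_2L_3\,(4S-S'),
\]
where $S'$ is the cyclic sum of $(L_1-L_2)^2/L_3$. Hence
\[
\Pi\,\tilde T=W+\tfrac12r^2(4S-S')+3r^4 .
\]
Finally, at the vertex opposite the third side,
\[
(L_1-L_2)^2=\big((x-y)\cdot(x+y)\big)^2\le L_3\,(2L_1+2L_2-L_3).
\]
So $S'\le3S$, and the lemma follows.
\end{proof}

\end{document}
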